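# The number of variables needed to distinguish or define uncoloured graphs is EXPTIME-hard to approximate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Flum and Liu used Cai–Fürer–Immerman graphs to show that equivalence of uncoloured graphs in $k$-variable first-order logic is coNP-hard. We show that it is EXPTIME-complete, with an essentially optimal gap. For uncoloured $n$-vertex graphs of maximum degree 3, it is EXPTIME-hard to tell whether $n^\varepsilon$ variables without counting suffice or $n^{1-\varepsilon}$ variables are needed even with counting. For fixed $k$ we prove an unconditional $n^{\Omega(k)}$ time lower bound that survives every constant-factor gap.

## 1. Introduction

Let $L^k$ be first-order logic with $k$ variables, and let $C^k$ be its extension by counting quantifiers. Write $\mathrm{sep}_L(G,H)$ for the least $k$ such that an $L^k$-sentence distinguishes the finite graphs $G$ and $H$. Write $\mathrm{def}_L(G)$ for the least $k$ such that an $L^k$-sentence defines $G$ up to isomorphism. Define $\mathrm{sep}_C$ and $\mathrm{def}_C$ likewise. Up to an additive 1, $\mathrm{def}_C$ is the Weisfeiler–Leman (WL) dimension. For non-isomorphic $n$-vertex graphs,

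$$1\le \mathrm{sep}_C(G,H)\ \le\ \mathrm{sep}_L(G,H),\ \mathrm{def}_C(G)\ \le\ \mathrm{def}_L(G)\le n+1. \tag{1}$$

### Previous results

Grohe [9] proved that $L^k$- and $C^k$-equivalence are P-complete for fixed $k\ge2$. When $k$ is part of the input, Seppelt [17] and Lichter, Raßmann and Schweitzer [14] proved that $C^k$-equivalence is coNP-hard. The latter paper also proves that computing the WL dimension is NP-hard.

Chen, Flum and Liu [7] showed that the uncoloured CFI graphs $Y(G),\tilde Y(G)$ are non-isomorphic, and are $C^k$-equivalent exactly when $G$ has tree-width at least $k$. From this they derived their concluding result, Theorem 13.2: **$L^k$-equivalence is coNP-hard.** Since tree-width is in NP, this route stops at coNP.

For the one-sided *existential* pebble game, EXPTIME-completeness is due to Kolaitis and Panttaja [13], and an $n^{\Omega(k)}$ time bound to Berkholz [3].

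I also recall 2026 announcements by OpenAI of gap-free results for counting logic. These are EXPTIME-completeness of WL equivalence (also for subcubic graphs) and of WL identification, and an $n^{\Omega(k)}$ time bound for $k$-WL equivalence. I could not consult these manuscripts. I treat their statements as known and do not use them.

### New results

**Theorem 1.** Fix $0<\varepsilon<1/2$ and a language $\mathcal L\in\mathrm{EXPTIME}$. From a word $\xi$ one can compute in polynomial time two non-isomorphic uncoloured graphs $G,H$, of maximum degree 3 and the same order $n$, such that:

- if $\xi\in\mathcal L$, then $\mathrm{def}_L(G)\le n^{\varepsilon}$;
- if $\xi\notin\mathcal L$, then $\mathrm{sep}_C(G,H)\ge n^{1-\varepsilon}$.

The order $n$ can be made larger than any prescribed constant.

**Theorem 2.** There is an absolute constant $c>0$ with the following property. Fix positive integers $K\ge k$ with
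$$\beta:=ck/\log_2^2(2K/k)\ge1.$$
Consider pairs of uncoloured $n$-vertex graphs of maximum degree 3. No deterministic Turing machine running in time $O(n^\beta)$ accepts all pairs that $L^k$ distinguishes and rejects all $C^K$-equivalent pairs.

Both equivalences are decidable in time $n^{O(k)}$, and one may assume $k\le n+1$. Together with (1), the theorems give the following.

1. $L^k$-equivalence, with $k$ in the input, is EXPTIME-complete. For fixed $k$ its time complexity is $n^{\Theta(k)}$.
2. Each of the four parameters in (1), and hence the WL dimension, is EXPTIME-hard to approximate within a factor $n^{1-\varepsilon}$. Unconditionally, no polynomial-time algorithm achieves this factor, while the factor $n+1$ is trivial.
3. Suppose relations $\approx_k$ satisfy ${\equiv_{C^{ak}}}\Rightarrow{\approx_k}\Rightarrow{\equiv_{L^{\lfloor k/a\rfloor}}}$ for a constant $a$. Then deciding $\approx_k$ is EXPTIME-hard, and needs time $n^{\Omega(k)}$ for fixed $k$. This covers feasibility of the level-$k$ Lasserre relaxation of graph isomorphism, which is sandwiched in this way [1, 16].

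Our graphs are not of the form $Y(G)$. We do not settle the question in [7] of whether $L^k$ and $C^k$ agree on the pairs $Y(G),\tilde Y(G)$ for $k\ge3$.

### Method and credit

We encode an exponential computation by translation-invariant Horn rules and read each rule as a parity equation. We keep only $r$ small quotients of this large system. Expanders make the rules one-way, even against derivations far wider than the intended one. A condenser ensures that most quotients look like the large system near any small set.

The construction draws on CFI graphs [6], Grohe's one-way switches [9], hardness condensation [4, 15] and compressed CFI graphs [10]. The lower bound follows the width-versus-expansion method [2]. As I recall, the announcements above also simulate circuits whose gates have short addresses. The main new step is Proposition 3.

## 2. Compressing a program into a linear system

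All equations are over $\mathbb F_2$. We identify a finite set with its formal sum, so $+$ on sets is symmetric difference. The *length* of an equation is its number of variables, and $\|\Sigma\|$ is the total length of a system $\Sigma$.

A *derivation* from $\Sigma$ is a sequence of equations, each of which is in $\Sigma$, is $0=0$, or is the sum of two earlier ones. It has *width* $W$ if all its equations have length at most $W$. A *refutation* derives $0=1$.

### Programs

A *program* of arity $d$ over a finite $\mathbb F_2$-vector space $A$ has finitely many unary predicates. An *atom* is an expression $P(a)$, where $P$ is a predicate and $a\in A$ is its *address*. Some atoms are *facts*. The program also has *rules*
$$\rho:\qquad P_0(a)\leftarrow P_1(a+\delta_1)\wedge\dots\wedge P_d(a+\delta_d),$$
with fixed shifts $\delta_i\in A$.

An *instance* $e=(\rho,a)$ has a head $e_0$ and body atoms $e_1,\dots,e_d$. The *true* atoms form the least set that contains the facts and is closed under all instances. The *load* is the maximum number of occurrences of one predicate in rule bodies. A *sink* is an atom whose predicate occurs in no body.

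### The linear system

Let $\pi_1,\dots,\pi_r:A\to A'$ be linear maps. The $\omega$-th *quotient* has the same predicates and rules, with address space $A'$ and shifts $\pi_\omega\delta_i$. The map $\pi_\omega$ acts on atoms and instances through their addresses, and $(\pi_\omega e)_i=\pi_\omega(e_i)$.

Our variables are the atoms of the $r$ quotients, regarded as disjoint sets. For an atom $v$ of the program and an instance $E$ of a quotient, put
$$\langle v\rangle=\sum_{\omega=1}^r\pi_\omega v,\qquad \partial E=E_0+\dots+E_d.$$
Extend both notations additively to sets. Every instance $e$ of the program satisfies
$$\sum_{\omega=1}^r\partial(\pi_\omega e)=\sum_{i=0}^d\langle e_i\rangle. \tag{2}$$

Fix a set $Z$ of sinks. For each $\gamma\in Z$, fix a bit $b_\gamma$ and a term $u_\gamma$ that is either $0$ or a single variable. The system $\Sigma$ consists of:

- **(R)** $\partial E=0$ for every instance $E$ of every quotient;
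- **(F)** $\langle v\rangle=0$ for every fact $v$;
- **(S)** $\langle\gamma\rangle+u_\gamma=b_\gamma$ for every $\gamma\in Z$.

**Proposition 3.**

(a) If $v$ is true, then $\langle v\rangle=0$ is derivable in width $(d+1)r$.

(b) Let $d,r\ge32$ and $W\ge r$. Suppose that the load is at most $\Lambda$ and that the body predicates of each rule are distinct. Put $\eta=1/(32d\Lambda)$, and assume:

- **(H1)** In each instance, either all body atoms are true or at least half are false.
- **(H2)** In each quotient, every set $C$ of at most $8W$ instances has at least $\frac{31}{32}d|C|$ distinct body atoms.
- **(H3)** Every $S\subseteq A$ with $|S|\le64dW/r$ satisfies $\frac1r\sum_\omega|\pi_\omega S|\ge(1-\eta)|S|$, where $\pi_\omega S$ is the image set.

If all atoms in $Z$ are false, then $\Sigma$ has no refutation of width $W$.

**Proof.** (a) Use induction on the generation of the true atoms. Facts are covered by (F). Given an instance $e$ with true body, add up the equations $\partial(\pi_\omega e)=0$, and then add $\langle e_i\rangle=0$ for $i=1,\dots,d$. By (2) the result is $\langle e_0\rangle=0$. Only the variables $\pi_\omega e_i$ appear in these steps.

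(b) Call a set $B$ of atoms *sparse* if every instance has at most $3d/4$ body atoms in $B$.

**Claim.** Let $B$ be sparse with $|B|\le64W/r$. For each $\omega$, let $C_\omega$ be a set of at most $8W$ instances of quotient $\omega$. Put $y=\langle B\rangle+\sum_\omega\partial C_\omega$. Then
$$|y|\ge r|B|/16\qquad\text{and}\qquad |C_\omega|\le|y|+|B|\ \text{ for all }\omega.$$

*Proof of the claim.* Let $B^+$ be the set of instances having a body atom in $B$. Then $|B^+|\le\Lambda|B|$, and each rule has at most $d|B|$ instances in $B^+$. Put
$$\lambda_\omega=|B|-|\pi_\omega B|,\qquad \mu_\omega=|B^+|-|\pi_\omega B^+|.$$
Apply (H3) to $B$ one predicate at a time, and to $B^+$ one rule at a time. This shows that the average of $\lambda_\omega$ is at most $|B|/32$, and the average of $\mu_\omega$ is at most $|B|/(32d)$.

Fix $\omega$. Let $U\subseteq\pi_\omega B$ be the part of $\langle B\rangle$ in this quotient, and let $D=\partial C_\omega$. The part of $y$ in this quotient is $y_\omega=U+D$. Counting points with exactly one preimage in $B$ gives $|U|\ge|B|-2\lambda_\omega$.

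By (H2), at least $\frac{30}{32}d|C_\omega|$ atoms occur exactly once in the bodies of $C_\omega$. The heads cancel at most $|C_\omega|\le d|C_\omega|/32$ of them. Hence
$$|D|\ge\tfrac{29}{32}d|C_\omega|. \tag{3}$$
In particular $|C_\omega|\le|D|\le|y|+|B|$, which is the second assertion.

Now let $E\in C_\omega$, and suppose that $E_i\in U$ with $i\ge1$. Choose $v\in B$ with $\pi_\omega v=E_i$. The rule of $E$ has a unique instance $e$ with $e_i=v$. This instance lies in $B^+$ and satisfies $\pi_\omega e=E$.

Consequently, if $E$ has at most one preimage in $B^+$, sparseness shows that at most $3d/4$ body atoms of $E$ lie in $U$. At most $\mu_\omega$ instances have two or more preimages in $B^+$. Counting the heads too, and using (3),
$$|D\cap U|\le\tfrac{25}{32}d|C_\omega|+d\mu_\omega\le\tfrac78|D|+d\mu_\omega .$$
Since $|D|\le|U|+|D\setminus U|$, we obtain
$$|U|=|D\cap U|+|U\setminus D|\le\tfrac78|U|+|y_\omega|+d\mu_\omega.$$
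Thus $|y_\omega|\ge|B|/8-\lambda_\omega/4-d\mu_\omega$. Summing over $\omega$ gives
$$|y|\ge r|B|\left(\tfrac18-\tfrac1{128}-\tfrac1{32}\right)\ge r|B|/16.$$
This proves the claim.

We now show that every line $z=b$ of a width-$W$ derivation has a representation
$$z=\langle B\rangle+\sum_\omega\partial C_\omega+\sum_{\gamma\in S}(\langle\gamma\rangle+u_\gamma),\qquad b=\sum_{\gamma\in S}b_\gamma, \tag{4}$$
in which $B$ consists of true atoms, $S\subseteq Z$, and
$$|B|+|S|\le32W/r,\qquad |C_\omega|\le3W. \tag{5}$$
This is clear for the equations of $\Sigma$ and for $0=0$.

For a sum of two lines, add their representations. This gives (4) with $|B|+|S|\le64W/r\le2W$ and $|C_\omega|\le6W$.

Suppose $B$ is not sparse, and let $e$ be an instance witnessing this. By (H1), the whole body of $e$ is true, and hence so is its head. Replace $B$ by $B+e_0+\dots+e_d$, and each $C_\omega$ by $C_\omega+\pi_\omega e$. By (2), this preserves (4). The set $B$ still consists of true atoms and is strictly smaller. After at most $2W$ such steps, $B$ is sparse and $|C_\omega|\le8W$.

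The atoms of $S$ are false sinks, so $B\cup S$ is a disjoint union and is sparse. Apply the claim to $B\cup S$, with $y=z+\sum_{\gamma\in S}u_\gamma$. It gives $r(|B|+|S|)/16\le|z|+|S|$. As $r\ge32$,
$$|B|+|S|\le32|z|/r. \tag{6}$$
The claim also gives $|C_\omega|\le|z|+|B|+2|S|\le3W$. This restores (5).

Finally, $0=1$ is not in $\Sigma$, so it could only arise as a sum. But $z=0$ forces $S=\emptyset$ by (6), and then $b=0$. ∎

## 3. Condensers and expanders

The next lemma is the construction of Guruswami, Umans and Vadhan [11], in the linear form observed by Cheraghchi [8]. We repeat their proof because we use an arbitrary set of evaluation points.

**Lemma 4.** Let $q,h\ge2$ be powers of two, and let $m\ge2$, $w\ge1$ and $r\le q$. There are $\mathbb F_2$-linear maps $\pi_1,\dots,\pi_r:\mathbb F_q^m\to\mathbb F_q^w$ with
$$\sum_\omega|\pi_\omega S|\ge(r-mhw)|S|\qquad\text{whenever }|S|\le h^w.$$
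They are computable in time polynomial in $q,m,h,w$.

**Proof.** Compute an irreducible $p\in\mathbb F_q[Y]$ of degree $m$. In characteristic two this takes deterministic polynomial time [18]. Identify $\mathbb F_q^m$ with the polynomials $f$ of degree less than $m$, and put $f_i=f^{h^i}\bmod p$. For $r$ distinct points $y_\omega\in\mathbb F_q$, define
$$\pi_\omega f=(f_0(y_\omega),\dots,f_{w-1}(y_\omega)).$$
These maps are additive because $h$ is a power of two.

Put $a=r-mhw$, and suppose that $\sum_\omega|\pi_\omega S|<a|S|$. By counting coefficients, there is a nonzero polynomial
$$Q=\sum_{0\le j<|S|}c_j(Y)\,T_0^{j_0}\cdots T_{w-1}^{j_{w-1}},\qquad\deg c_j<a,$$
that vanishes at all points $(y_\omega,\pi_\omega f)$ with $f\in S$. Here $j_0,\dots,j_{w-1}$ are the base-$h$ digits of $j$. As $p$ has no root in $\mathbb F_q$, we may divide by a power of $p$ and assume that some $c_j$ is nonzero modulo $p$.

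For $f\in S$, the polynomial $Q(Y,f_0,\dots,f_{w-1})$ has degree less than $r$ and has $r$ roots, so it is zero. Reducing modulo $p$, every $f\in S$ is a root of $\sum_jc_jT^j$ over the field $\mathbb F_q[Y]/(p)$. This polynomial is nonzero and has degree less than $|S|$, a contradiction. ∎

**Lemma 5.** Fix $0<\alpha\le1$ and put $c_\alpha=4\lceil1/\alpha\rceil$. Let $M\ge2$, let $0<\eta\le1/32$, and let $J\ne0$ be a subspace of $\mathbb F_2^M$. In time polynomial in $M/\eta$ one can compute linear maps $\pi_1,\dots,\pi_r:\mathbb F_2^M\to A'$, all injective on $J$, such that
$$32\le r\le(M/\eta)^{c_\alpha},\qquad |A'|\le(M/\eta)^{c_\alpha}|J|^{1+\alpha},$$
and $\frac1r\sum_\omega|\pi_\omega S|\ge(1-\eta)|S|$ whenever $|S|\le|J|$.

**Proof.** Let $g$ be the least power of two that is at least $2M^2/\eta$. Then $256\le g\le(M/\eta)^2$. Apply Lemma 4 with
$$h=g^{\lceil1/\alpha\rceil},\qquad r=q=hg,\qquad m=M,\qquad w=\lceil\log_h|J|\rceil\le M,$$
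and restrict the maps to $\mathbb F_2^M$. We have $q\le h^2\le(M/\eta)^{c_\alpha}$ and $q^w\le(h^w)^{1+\alpha}\le h^2|J|^{1+\alpha}$.

For $0<|S|\le|J|$, the average of the loss $1-|\pi_\omega S|/|S|$ is at most $M^2/g\le\eta/2$. A map that is not injective on $J$ has loss at least $1/2$ on $J$. So such maps form at most an $\eta$-fraction of the family. Discard them. At least 32 maps remain, and their average loss is at most $\eta$. ∎

A *wiring* consists of an $\mathbb F_2$-vector space $J$, an integer $\Delta$, finite sets $I'$ and $I=[3]\times[\Delta]\times I'$, and maps
$$\Gamma_i:I\times J\to I'\times J,\qquad \Gamma_i(j,t)=(\iota_i(j),\,t+g_i(j))\qquad(i\in[\Delta]).$$
Its *load* is the largest size of a fibre of a map $\iota_i$. It has *capacity* $N$ if $\sum_i|\Gamma_i(S)|\ge\frac{31}{32}\Delta|S|$ whenever $|S|\le N$.

**Lemma 6.**

(a) For every $N$ there is a wiring with $J=0$, $\Delta=64$, load 192 and capacity $N$.

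(b) Fix $0<\alpha'\le1/2$. For all large $X=2^u$, one can compute in time polynomial in $X$ a wiring with $|J|=X$, capacity $X$, $\Delta\ge32$ and $|I|\le X^{2\alpha'}$.

**Proof.** (a) Let $|I'|=D=2^{78}N$. Choose the maps $\iota_i$ independently and uniformly among the 192-to-1 maps $I\to I'$.

For a set of size $s\le N$, expose its $64s$ images one at a time. Each repeats an earlier value of the same map with conditional probability at most $192s/(192D-s)\le2s/D$. Failure requires more than $2s$ repeats. So the probability that some set of size $s$ fails is at most
$$(192\mathrm eD/s)^s\,2^{64s}\,(2s/D)^{2s}\le(2^{76}s/D)^s\le4^{-s}.$$
These bounds sum to less than 1.

(b) Apply Lemma 5 to $\mathbb F_2^u\times J$, where $J=\mathbb F_2^u$, with parameters $\alpha'$ and $\eta=1/32$. This gives $\Delta=u^{O(1)}$ maps, each injective on $J$. For each map, choose coordinates $A'\cong I'\times J$ in which it sends $(0,t)$ to $(0,t)$. By linearity the map then has the required form.

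We have $|I'|\le u^{O(1)}X^{\alpha'}$, so $|I|\le X^{2\alpha'}\le X$ for large $X$. Identify $I$ with a subset of $\mathbb F_2^u$ and restrict the maps. ∎

## 4. Programs that simulate machines

**Lemma 7.** Fix a deterministic one-tape Turing machine. Suppose that its running time on $\xi$, plus $|\xi|$, is less than $2^{\kappa}-2$. In time polynomial in $|\xi|+\kappa$ one can compute a program $\Pi_0$ over $\mathbb F_2^{2\kappa}$ with the following properties.

- It has arity 2 and load at most 3.
- It has $O(|\xi|+\kappa^4)$ predicates, rules and facts.
- The atoms of a predicate $\mathrm{Goal}$ are sinks. They are all true if the machine accepts $\xi$, and all false otherwise.

**Proof.** A *subcube* is a set obtained by fixing some coordinates. Any subcube $D$ is the set of true addresses of a predicate $\mathrm{Cube}_D$: take one point of $D$ as a fact, and add a rule $\mathrm{Cube}_D(a)\leftarrow\mathrm{Cube}_D(a+\mathbf e_i)$ for each free coordinate $i$.

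Run the machine on a cyclic tape of length $2^\kappa$, repeating the halting configuration. Record the state in the scanned cell. The content of a cell is then a fixed function $\varphi$ of three cells of the previous configuration.

Read an address as a pair $(i,j)$ of $\kappa$-bit numbers. The atom $\mathrm{Cell}_s(i,j)$ will be true exactly when cell $j$ contains $s$ at time $i$. Row $i=0$ is specified by $O(|\xi|+1)$ facts and by $O(\kappa)$ subcubes that partition the blank interval.

Adding or subtracting 1 modulo $2^\kappa$ flips a set of bits determined by the number of trailing ones or zeros. Hence the addresses with $i\ne0$ split into $O(\kappa^3)$ subcubes $D$, on each of which the maps $(i,j)\mapsto(i-1,j+\nu)$, for $\nu=-1,0,1$, are translations by vectors $\delta_\nu$. For each $D$ and all symbols $s,s',s''$, add the rule
$$\mathrm{Cell}_{\varphi(s,s',s'')}(a)\leftarrow\mathrm{Cube}_D(a)\wedge\mathrm{Cell}_s(a+\delta_{-1})\wedge\mathrm{Cell}_{s'}(a+\delta_0)\wedge\mathrm{Cell}_{s''}(a+\delta_1).$$
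Induction on $i$ shows that the predicates have their intended meaning.

Add $\mathrm{Acc}(a)\leftarrow\mathrm{Cell}_s(a)$ for each $s$ containing the accepting state. Add $\mathrm{Acc}(a)\leftarrow\mathrm{Acc}(a+\mathbf e_i)$ for each coordinate $i$, and $\mathrm{Goal}(a)\leftarrow\mathrm{Acc}(a)$.

To obtain arity 2, split long bodies using auxiliary predicates, and repeat the atom in bodies of length one. Finally, suppose that $P=P^{(0)}$ has $t$ body occurrences. Replace them by new predicates $P^{(1)},\dots,P^{(t)}$, and add the rules $P^{(i+1)}(a)\leftarrow P^{(i)}(a)\wedge P^{(i)}(a)$ for $0\le i<t$. The load is now at most 3. ∎

Given $\Pi_0$ and a wiring, we define the *wired program* $\Pi$ over $A=\mathbb F_2^{2\kappa}\times J$. It has predicates $P^j$, for $P$ in $\Pi_0$ and $j\in I$. Its facts are all atoms $P^j(a,t)$ for which $P(a)$ is a fact.

Number the body occurrences of each predicate of $\Pi_0$ by distinct elements of $[3]$. Consider a rule $P(a)\leftarrow P_1(a+\delta_1)\wedge P_2(a+\delta_2)$ whose two occurrences have numbers $\sigma_1,\sigma_2$. For each $j\in I$, it gives the rule
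$$P^j(a,t)\leftarrow\bigwedge_{l=1}^2\ \bigwedge_{i=1}^{\Delta}P_l^{(\sigma_l,\,i,\,\iota_i(j))}\big(a+\delta_l,\ t+g_i(j)\big).$$
Thus $\Pi$ has arity $d=2\Delta$.

**Lemma 8.** The atom $P^j(a,t)$ is true in $\Pi$ if and only if $P(a)$ is true in $\Pi_0$. The body predicates of each rule of $\Pi$ are distinct, the load of $\Pi$ is at most that of the wiring, and (H1) holds. If the wiring has capacity $8W$ and every $\pi_\omega$ is injective on $J$, then (H2) holds.

**Proof.** The first statement follows by induction in each direction. It shows that truth is constant on each half $l=1,2$ of a body, which gives (H1).

A body predicate $P_l^{(\sigma_l,i,j')}$ determines the rule of $\Pi_0$ and the position $(l,i)$ in which it is used. It is used only for those $j$ with $\iota_i(j)=j'$. This proves distinctness and the load bound.

It also shows that (H2) can be checked separately for each rule of $\Pi_0$ and each half $l$. The quotient instances coming from one rule of $\Pi_0$ are indexed by $I\times A'$. Split them according to the cosets of $\pi_\omega(J)$ in $A'$. Different cosets give different body atoms. On one coset, identified with $J$, the map to the body atom in position $(l,i)$ is a translate of $\Gamma_i$. So a set of $s\le8W$ instances in this coset has at least $\frac{31}{32}\Delta s$ body atoms in each half. Summing gives (H2). ∎

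## 5. From linear systems to uncoloured subcubic graphs

### Splitting long equations

Let the equations of $\Sigma$ have lengths between 1 and $\ell$. For each equation $e:x_1+\dots+x_l=b_e$, choose a graph on $[l]$ of degree at most $D_0$ in which every set $U$ has at least $\theta\min(|U|,l-|U|)$ outgoing edges. Here $0<\theta\le1$. Paths give $D_0=2$ and $\theta=1/\ell$. Bounded-degree expanders, which exist on every number of vertices, give absolute constants $D_0$ and $\theta$.

Introduce a new variable $y_f$ for each edge $f$. Replace $e$ by the $l$ equations with left sides $x_i+\sum_{f\ni i}y_f$, where the right side is $b_e$ for $i=1$ and $0$ otherwise. Call the resulting system $\Sigma'$.

**Lemma 9.** Every equation of $\Sigma$ is derivable from $\Sigma'$ in width $(D_0+1)\ell$. If $\Sigma'$ has a refutation of width $W$, then $\Sigma$ has one of width $5W/\theta$.

**Proof.** For the first statement, add the $l$ equations that replace $e$.

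For the second, associate with each line of the refutation the sets $U_e\subseteq[l_e]$ of replacement equations used an odd number of times in obtaining it. Put $m_e=\min(|U_e|,l_e-|U_e|)$. The line contains at least $\theta\sum_em_e$ edge variables.

*Round* the line to the sum of those $e\in\Sigma$ with $|U_e|>l_e/2$. Rounding removes the edge variables and changes at most $\sum_em_e$ other variables. So the rounded line has length at most $W/\theta$. An equation of $\Sigma'$ rounds to $0=0$ or to an equation of $\Sigma$. The line $0=1$ has all $m_e=0$ and rounds to itself.

Suppose a line is the sum of two others, with parameters $m_e,m'_e,m''_e$. Its rounding is the sum of the other two roundings and some equations $e\in\Sigma$. For each such $e$, the three rounding errors sum to the set $[l_e]$, so $l_e\le m_e+m'_e+m''_e$. These equations therefore have total length at most $3W/\theta$. Adding them one at a time keeps the width at most $5W/\theta$. ∎

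### The graphs

The next construction is of CFI type [6].

**Lemma 10.** Fix $\ell_0$, and let $\Sigma$ have equations of lengths between 1 and $\ell_0$. One can compute in polynomial time uncoloured graphs $G_0,G_1$ of maximum degree 3 and the same order $n$, where $|\Sigma|\le n=O(\|\Sigma\|\log(2\|\Sigma\|))$, such that:

(a) If $\Sigma$ has a refutation of width $W$, then $\mathrm{sep}_L(G_0,G_1)\le2W+O(1)$.

(b) If, for every variable $x$, one of $x=0$ and $x=1$ is derivable in width $W$, then $\mathrm{def}_L(G_0)\le2W+O(1)$.

(c) If $\Sigma$ has no refutation of width $\ell_0K$, then $G_0$ and $G_1$ are $C^K$-equivalent.

**Proof.** Let the equation $e$ have variable set $V_e$ and right side $b_e$.

*The skeleton.* We first build a graph whose nodes $u$ have *scopes* $S(u)$, which are sets of variables. For each $e$ and each $x\in V_e$, take a path
$$p_{e,x},\,u_1,\dots,u_l,\,q_{e,x},\qquad l=|V_e|.$$
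These nodes *belong to* $e$. Their scopes satisfy
$$S(p_{e,x})=S(u_1)=\{x\}\subset S(u_2)\subset\dots\subset S(u_l)=S(q_{e,x})=V_e,$$
where each inclusion adds one variable. For each $e$, join the nodes $q_{e,x}$ in a path. For each $x$, join the nodes $p_{e,x}$ in a path, and call one of them $p_x$.

*Coloured graphs.* For $\beta\in\{0,1\}$, the graph $X_\beta$ has vertices $(u,f)$ with $f:S(u)\to\mathbb F_2$. Join $(u,f)$ to $(u',f')$ if $uu'$ is a skeleton edge and $f,f'$ agree on their common domain. A skeleton neighbour with a larger scope contributes two neighbours, and any other contributes one. So all degrees are between 1 and 3.

The colour of $(u,f)$ records $u$. If $u=q_{e,x}$, it also records the bit $\sum_{x'\in V_e}f(x')+\beta b_e$.

*Removing the colours.* Name the colours by binary words of a common logarithmic length $\lambda$, all beginning with 0. A *tag* for a colour is a path $t_0,\dots,t_{\lambda+1}$ with two additions. There is a pendant leaf at $t_i$ whenever bit $i$ of the name is 1. There is also a triangle through $t_{\lambda+1}$ and two new vertices, one of which carries a pendant leaf.

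Replace each edge $vv'$ of $X_\beta$ by a path $v,s,s',v'$. Attach a tag for the colour of $v$ with $t_0=s$, and a tag for the colour of $v'$ with $t_0=s'$. The result is $G_\beta$. It has maximum degree 3 and satisfies the size bounds.

The only triangles are those in the tags. Consider a non-backtracking walk of length $\lambda+1$ that starts on a triangle and leaves it at the first step. Since $t_1$ has no leaf, this walk must be $t_{\lambda+1},\dots,t_0$. The degrees along it spell the colour. So the vertices $t_0$ with a given tag, and the vertices $t_1$, are definable with $O(1)$ variables.

The original vertices of a colour are those neighbours of the corresponding $t_0$'s that are neither a $t_0$ nor a $t_1$. Two original vertices are adjacent in $X_\beta$ exactly when a path of length three joins them in $G_\beta$. Hence the same $O(1)$-variable formulas define $X_\beta$ inside $G_\beta$ for both values of $\beta$.

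For $x\in S(u)$, fix a skeleton path from $u$ to $p_x$ all of whose scopes contain $x$. There is a walk over this path starting at $(u,f)$, and every such walk ends at $(p_x,f(x))$. Thus the *reading map* $(u,f)\mapsto(p_x,f(x))$ is also definable with $O(1)$ variables.

*Proof of (a).* For each line $z=b$ of a width-$W$ derivation we construct a formula $\psi(v_x:x\in z)$ with two properties:

1. In $G_0$ it holds at the tuple $v_x=(p_x,0)$.
2. In $G_\beta$ it implies that $v_x=(p_x,c_x)$ for bits $c_x$ with $\sum_{x\in z}c_x=\beta b$.

For $e\in\Sigma$, fix $x_0\in V_e$. The formula says that the $v_x$ are the readings of one vertex of colour $(q_{e,x_0},0)$. For $0=0$, use a true sentence. For a sum of two lines, take the conjunction of their formulas and existentially quantify the variables that cancel. Both properties are preserved.

Every subformula has at most $2W+O(1)$ free variables, so after renaming, $2W+O(1)$ variables suffice. The formula for $0=1$ is true in $G_0$ and false in $G_1$.

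*Proof of (b).* The formula for $x=0$ or $x=1$ defines the vertex $(p_x,0)$ in $G_0$. Using the reading maps, we can then define every vertex $(u,f)$. A subdivision vertex is determined by the ordered pair of ends of its edge. The vertices of its tag can be defined one after another, since the new neighbours at each step have different degrees.

So every vertex of $G_0$ is the unique solution of a formula with $2W+O(1)$ variables. Take the sentence saying that each of these formulas has exactly one solution, that these solutions exhaust the graph, and that their equalities and adjacencies are those of $G_0$. It defines $G_0$.

*Proof of (c).* The *block* of $e$ consists of the vertices over nodes belonging to $e$, the subdivision vertices adjacent to them, and the tags of those subdivision vertices. The blocks partition $G_\beta$.

Let $g:V_e\to\mathbb F_2$ satisfy $e$. The scopes of the nodes of $e$, and of their neighbours, lie in $V_e$. So the translation $(u,f)\mapsto(u,f+g|_{S(u)})$ induces an isomorphism $\tau_{e,g}$ from the block of $e$ in $G_0$ to that in $G_1$. In particular, the two graphs have the same order. If $g$ and $g'$ agree on $V_e\cap V_{e'}$, then $\tau_{e,g}\cup\tau_{e',g'}$ also preserves edges and non-edges between the two blocks.

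Put $W=\ell_0K$. For a set $U$ of at most $W$ variables, let $\mathcal D_U$ be the set of equations on $U$ that are derivable in width $W$. This is a vector space that does not contain $0=1$. Call its solutions *good* assignments on $U$.

Let $U\subseteq U'$ with $|U'|\le W$. Then $\mathcal D_U$ consists of exactly those equations of $\mathcal D_{U'}$ that are supported on $U$. By linear algebra, the good assignments on $U$ are exactly the restrictions of the good assignments on $U'$.

By Hella's theorem [12], two graphs are $C^K$-equivalent if Duplicator wins the bijective $K$-pebble game. In each round Spoiler lifts a pair of pebbles, Duplicator chooses a bijection, and Spoiler places the pair on a vertex and its image. Duplicator must keep the pebbled map a partial isomorphism.

She maintains a good assignment $g$ on the union of the sets $V_e$ of the pebbled blocks, such that the pebbles correspond under the maps $\tau_{e,g}$. When a pair is lifted, she restricts $g$. For each $e$ separately, she then chooses a good extension $g_e$ that also covers $V_e$. Its domain has size at most $W$, and it satisfies $e$. She plays the union of the maps $\tau_{e,g_e}$. If Spoiler chooses the block of $e$, she replaces $g$ by $g_e$. This strategy wins. ∎

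## 6. Proofs of the theorems

### Proof of Theorem 1

Put $\alpha=\varepsilon/7$ and $\alpha'=\alpha/(6c_\alpha)$. Take a one-tape exponential-time machine for $\mathcal L$. Apply Lemma 7 with $\kappa\ge|\xi|$ polynomial in $|\xi|$ and larger than a suitable constant. Let $N\ge2\kappa$, polynomial in $\kappa$, bound the numbers of predicates, rules and facts of $\Pi_0$. Let $X$ be the least power of two with $X^{\alpha'}\ge N$. Then $X$ is polynomial in $|\xi|$, and we may assume that it is large.

Wire $\Pi_0$ using Lemma 6(b). The arity $d$, the load $\Lambda$ and $|I|$ are all at most $X^{2\alpha'}$. Put $M=\dim A=2\kappa+\log_2X$ and $\eta=1/(32d\Lambda)$. Then $M/\eta\le X^{6\alpha'}$. Lemma 5 gives maps $\pi_\omega$, injective on $J$, with
$$32\le r\le X^\alpha,\qquad |A'|\le X^{1+2\alpha}.$$

Put $W=\lfloor X/(2d)\rfloor\ge r$. Then $8W\le X$ and $64dW/r\le X$. By Lemmas 5 and 8, conditions (H1)–(H3) hold.

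The system has polynomially many variables in $\kappa$, whereas $\Pi$ has at least $2^{2\kappa}$ Goal atoms. Choose a Goal atom $\gamma_*$, and a Goal atom $\gamma_x$ for every variable $x$, all distinct. As equations (S), take
$$\langle\gamma_*\rangle=1,\qquad \langle\gamma_x\rangle+x=0.$$
The resulting system $\Sigma$ is computable in polynomial time. Its equations are nonempty and have length at most $\ell=\max(d,r)+1=O(X^\alpha)$. Moreover,
$$\|\Sigma\|=O(rN|I||A'|\ell)=O(X^{1+4\alpha+3\alpha'}).$$

Split the equations along paths to obtain $\Sigma'$, and apply Lemma 10 to $\Sigma'$ with $\ell_0=3$. There are at least $X$ equations (F), so the resulting graphs have order
$$X\le n\le X^{1+5\alpha}.$$

*Suppose $\xi\in\mathcal L$.* All Goal atoms are true. By Proposition 3(a) and Lemma 9, $\Sigma'$ derives $0=1$, and $x=0$ for every variable $x$ of $\Sigma$, in width $O(dr)=O(X^{2\alpha})$. Summing the equations on an initial segment of a path, and cancelling these variables, gives a value for each edge variable in the same width. By Lemma 10(b),
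$$\mathrm{def}_L(G_0)=O(X^{2\alpha}),\qquad\text{so}\qquad \mathrm{def}_L(G_0)\le X^{7\alpha}\le n^\varepsilon.$$

*Suppose $\xi\notin\mathcal L$.* All Goal atoms are false. By Proposition 3(b), $\Sigma$ has no refutation of width $W$. By Lemma 9, $\Sigma'$ has none of width $W/(5\ell)=\Omega(X^{1-\alpha-2\alpha'})$. By Lemma 10(c),
$$\mathrm{sep}_C(G_0,G_1)\ge X^{1-2\alpha}\ge n^{1-\varepsilon},$$
where the last step uses $(1+5\alpha)(1-7\alpha)<1-2\alpha$.

It remains to ensure that the output graphs are non-isomorphic. Test $\Sigma'$ by Gaussian elimination. If it is unsatisfiable, it has a refutation of some width, so $G_0\not\cong G_1$ by Lemma 10(a). Output $(G_0,G_1)$.

If $\Sigma'$ is satisfiable, then $\xi\notin\mathcal L$. Output a fixed pair of uncoloured CFI graphs over a sufficiently large cubic expander. These are cubic and non-isomorphic, and their $\mathrm{sep}_C$ is linear in their order [7]. ∎

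### Proof of Theorem 2

Split equations along expanders, so that $D_0$ and $\theta$ are absolute constants. Put $d=128$, $\Lambda=192$ and $\eta=1/(32d\Lambda)$. For a sufficiently large absolute constant $c_1$, put
$$r=\lfloor k/c_1\rfloor,\quad W=\lceil5(D_0+1)K/\theta\rceil,\quad w=\lceil\log_2(64dW/r)\rceil,\quad m=\lfloor\eta r/(2w)\rfloor.$$

Write $\lambda=\log_2(2K/k)\ge1$. The assumption $\beta\ge1$ gives $k/\lambda\ge1/c$. For small $c$ we therefore have $r\ge32$ and $m\ge15$. We also have $w=\Theta(\lambda)$ and $m=\Theta(k/\lambda)$, with absolute implied constants.

Put $a=\lfloor m/5\rfloor$. By the time hierarchy theorem, some language $\mathcal L$ is decidable in multitape time $O(|\xi|^a)$ but not in time $O(|\xi|^{a-1})$. A one-tape machine decides it in time $O(|\xi|^{2a})$. We reduce $\mathcal L$ to the problem of the theorem. From here on, $O$-constants may depend on $k$ and $K$, and we ignore finitely many short inputs.

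Let $q$ be the least power of two that is at least $|\xi|$, and put $\kappa=\lfloor(m\log_2q)/2\rfloor$. Then $2^\kappa\ge|\xi|^{m/2}/2$, so Lemma 7 applies. Wire its program with a fixed wiring of capacity $8W$ from Lemma 6(a). As $J=0$, Lemma 8 gives (H1) and (H2).

Embed $A=\mathbb F_2^{2\kappa}$ linearly in $\mathbb F_q^m$, and use the maps of Lemma 4 with $h=2$. Since $2^w\ge64dW/r$ and $2mw\le\eta r$, condition (H3) holds. Take a single equation (S), namely $\langle\gamma\rangle=1$ for one Goal atom $\gamma$. Apply Lemmas 9 and 10, with $\ell_0=D_0+1$.

If $\xi\in\mathcal L$, then $\Sigma'$ has a refutation whose width is at most an absolute constant times $r$. By the choice of $c_1$, the logic $L^k$ distinguishes the two graphs.

If $\xi\notin\mathcal L$, then $\Sigma$ has no refutation of width $W$. So $\Sigma'$ has none of width $(D_0+1)K$, and the graphs are $C^K$-equivalent.

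We have $\|\Sigma\|=O(|\xi|q^w)$, so the graphs have order $O(|\xi|^{w+2})$. The construction takes time polynomial in this bound, with an absolute exponent. An $O(n^\beta)$-time algorithm would therefore decide $\mathcal L$ in time $O(|\xi|^{c_2w\beta})$, for an absolute constant $c_2$.

Now $c_2w\beta$ is at most an absolute constant times $ck/\lambda$, while $a-1$ is at least a positive absolute constant times $k/\lambda$. For small enough $c$ this gives $c_2w\beta\le a-1$, contradicting the choice of $\mathcal L$. ∎
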